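\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\textup{vol}}

\begin{document}

\title{Deterministic Negative-Weight Shortest Paths\\ in $\tilde O(m+n\log W)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve single-source shortest paths with integer weights at least $-W$ deterministically in $\tilde O(m+n\log W)$ time on the word RAM, where $\tilde O$ hides powers of $\log n$ and $\log\log W$. Previous deterministic near-linear time algorithms pay the factor $\log W$ on every edge. Our overhead per edge is polynomial in $\log(n^2/m)+\log\log(nW)$. The algorithm also finds a minimum mean cycle.
\end{abstract}

\section{Introduction}

The input to negative-weight single-source shortest paths is a directed graph with $n$ vertices, $m$ edges, and integral weights at least $-W$. Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW} solved the problem in near-linear time with randomization, and the best randomized bound of this kind is now $O((m+n\log\log n)\log(nW)\log n\log\log n)$~\cite{BCF,LMR}. Deterministic algorithms were found independently by Haeupler, Jiang, and Saranurak~\cite{HJS} and by Li~\cite{Li}. Li's algorithm takes $O((m+n\log\log n)\log(nW)\log^3n)$ time, and Duong~\cite{Duong} has removed one factor of $\log n$ from this bound.

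All of these algorithms use scaling~\cite{Goldberg}. They run $\Theta(\log(nW))$ phases, and each phase spends at least constant time on every edge. We show that the edges need not pay for the phases.

\begin{theorem}\label{thm:main}
Consider a directed graph without loops or parallel edges whose weights are integers at least $-W$, where $W\ge1$, and let $\lambda=\log(n^2/m)+\log\log(nW)$. There is a deterministic algorithm that finds a negative-weight cycle or computes single-source shortest paths in time
\[ O\big((m+n\log(nW)\log^3n)\cdot\lambda^7\big). \]
If all weights lie in $[-W,W]$, it also finds a minimum mean cycle within this time.
\end{theorem}

Whenever $m\ge n\log W$, the running time is $m\log^{O(1)}n$, with no dependence on $W$. For example, when $m=n^{3/2}$ and $W=2^{\sqrt n}$, it is $\tilde O(n^{3/2})$, whereas the bounds above are at least $n^2$. The theorem also gives an improvement for polynomially bounded weights: it beats the randomized bound of~\cite{LMR} for all $m\ge n^2/2^{(\log n)^{2/7}}$.

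The statement one would most like is a deterministic $m\log^{O(1)}n$ bound for every graph and every $W$, and we do not prove it. The term $n\log W$ remains, so we gain nothing when $m=O(n)$. For polynomially bounded weights and $m\le n^{2-\Omega(1)}$, the earlier algorithms are faster. Our algorithm also depends on the word RAM and does not handle real weights.

\paragraph{Related work.}
Algorithms for real weights avoid scaling altogether. Starting from Fineman's improvement over Bellman-Ford~\cite{Fineman}, they have reached $n^{2+o(1)}$ time~\cite{KS,LLZ} and then $m^{1+o(1)}$ time~\cite{HLLZ}, using randomization. Minimum-cost flow gives a deterministic $m^{1+o(1)}\log W$ bound~\cite{vdB}, and a randomized near-linear time flow algorithm was recently announced~\cite{MCF}. Word-level parallelism was applied to dense graph problems, including non-negative shortest paths and assignment, by Cheriyan and Mehlhorn~\cite{CM}.

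\subsection{Our Techniques}

A machine word has $L=\log(nW)$ bits, and there are $O(L)$ phases. We arrange that a phase needs only $O(\lambda)$ bits per edge, pack the edges into words, and run the phase in $\lambda^{O(1)}/L$ time per edge. This takes three ingredients.

First, a phase sees the slack of each edge only up to a constant factor, and it takes a damped step that can at most halve that slack. A floating-point approximation with $\Theta(2^j)$ bits therefore stays useful for $2^j$ phases. We keep one approximation for each $j$ and recompute it from the next finer one, much as Lehmer~\cite{Lehmer} runs Euclid's algorithm on leading digits.

Second, Dijkstra's algorithm has to run without touching edges one at a time. Here we adapt ideas from external memory, namely the buffered repository tree~\cite{BGVW}, which we implement with the logarithmic method~\cite{BS} and packed sorting~\cite{AH,Batcher}.

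Third, a phase can afford only $\lambda^{O(1)}$ passes over the edges, and $\lambda$ may be far smaller than $\log n$. We start from the padded decomposition of Li~\cite{Li}, in the ordered form used in~\cite{HJS,Duong}, and change it in two ways. A ball with few vertices spans few edges, so we let its padding be much larger than the ball itself and charge it the \emph{square} of its size. A size-dependent growth argument in the style of Seymour~\cite{Seymour} (see also~\cite{LMR,Duong}) then needs only $O(\log\log n)$ steps for such balls. Moreover, we never recurse on the diameter. We search for the scale at which the decomposition is about to fail, and use the failure to bound the relevant part of every shortest path.

\subsection{Preliminaries}

We use the word RAM with words of $\Omega(\log(nW))$ bits, and each input weight occupies $O(1)$ words. Logarithms are binary, and we assume $n\ge4$ and $m\ge1$. Walks may repeat vertices, while cycles are simple. A potential $\psi$ is \emph{valid} for edge costs $c$ if $c(u,v)+\psi(u)-\psi(v)\ge0$ on every edge. Given a valid potential, Dijkstra's algorithm can be run with these costs~\cite{Johnson}.

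We round $\lambda$ and $\log n$ up to integers and define
\[ L=\lceil\log(nW)\rceil,\qquad s=\Big\lceil\frac m{nL\log^3n}\Big\rceil,\qquad D=sL\log^3n,\qquad \tau=\frac{\lambda^4}L. \]
The \emph{volume} of a vertex is $\vol(v)=\deg(v)+D$, where the degree counts both directions and always refers to the input graph $G=(V,E)$. The volume of a set is the sum over its vertices. We have
\begin{equation}\label{eq:params}
s\le n,\qquad m\le nD\le m+nL\log^3n,\qquad \vol(V)\le3nD,\qquad \log(n/s)=O(\lambda),
\end{equation}
as well as $\log\log n\le\log L\le\lambda=O(L)$. Our target running time is $O(\lambda^7nD)$. We will repeatedly use
\begin{equation}\label{eq:budget}
s\lambda^4\log^3n=\tau D\le\tau\,\vol(v)\qquad\text{for every vertex }v.
\end{equation}

Small subproblems are solved by the following result. Li's algorithm would serve equally well, at the price of another $\log n$ in the vertex term of \Cref{thm:main}.

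\begin{theorem}[Duong~\cite{Duong}]\label{thm:base}
For integral weights at least $-W$, a deterministic algorithm returns a negative-weight cycle or single-source shortest paths in $O((m+n\log\log n)\log^2n\log(nW))$ time.
\end{theorem}

\section{Negative-Weight Shortest Paths}

In each phase, every edge has a \emph{length} $\ell(e)$, which is a power of two between $1$ and $\ell_{\max}$. Here $\ell_{\max}$ is the smallest power of two that is at least $32n$. The \emph{cost} of the edge is $c(e)=\ell(e)-16$. Distances always refer to lengths, and validity always refers to costs. A cycle is \emph{cheap} if its mean edge length is less than $32$. In particular, every negative-cost cycle is cheap.

\begin{theorem}[One phase]\label{thm:phase}
Given the lengths in the packed form of \Cref{sec:packed}, a deterministic algorithm outputs either a cheap cycle or a valid integral potential $\psi$ with $|\psi|\le15n$, in $O(\lambda^7nD/L)$ time.
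\end{theorem}

We first derive \Cref{thm:main} from this statement and then prove it. The packed form is accessed only through \Cref{lem:lengths,lem:ops}, whose proofs are in \Cref{sec:packed}.

\subsection{Scaling}

If $G$ is acyclic, shortest paths take linear time, so assume that it has a cycle. Lower every weight above $nW$ to $nW$. This does not change the set of negative-weight cycles. Let $M$ be the smallest power of two that is at least $2^{10}n^2$. We maintain an integral potential $\phi$, an integer $\mu$, a power of two $g$, and a stored cycle. The \emph{slack} of an edge is
\[ x(u,v)=Mw(u,v)+\phi(u)-\phi(v)-\mu. \]
The invariant is that every slack is at least $g$ and the stored cycle has mean slack at most $64g$. Narrowing these two bounds together is a form of the approximate binary search of Orlin and Ahuja~\cite{OA}.

Initially $\phi=0$, $g$ is the smallest power of two that is at least $2MnW$, $\mu=-2g$, and any cycle is stored. All slacks then lie in $[g,3g]$. While $g\ge8$, we perform the following round.
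\begin{enumerate}
\item Repeat the following phase $32$ times.
 \begin{enumerate}
 \item Set $\ell(e)=\min\{\ell_0(e),\ell_{\max}\}$, where $\ell_0(e)$ is some power of two in $[x(e)/g,\,4x(e)/g]$, and apply \Cref{thm:phase}.\label{step:lengths}
 \item If it returns a cheap cycle, store this cycle and skip the remaining repetitions.
 \item If it returns $\psi$, set $\phi\gets\phi+g\psi/8$ and $\mu\gets\mu+g$.
 \end{enumerate}
\item Halve $g$.
\end{enumerate}
There are $O(L)$ phases, and all numbers have $O(L)$ bits.

\begin{lemma}\label{lem:invariant}
The invariant is maintained, and no phase decreases a slack by more than a factor of two.
\end{lemma}
\begin{proof}
If a phase returns $\psi$, then $\psi(u)-\psi(v)\ge16-\ell(e)$ for each edge $e=(u,v)$. The new slack of $e$ is therefore at least
\[ x(e)+\frac g8(16-\ell(e))-g=x(e)+g-\frac{g\,\ell(e)}8\ge\frac{x(e)}2+g. \]
The mean slack of every cycle drops by exactly $g$, so after $32$ such phases the stored cycle has mean slack at most $32g$. If a phase returns a cheap cycle, then its total length is less than $32n\le\ell_{\max}$. All of its edges thus have $\ell(e)=\ell_0(e)\ge x(e)/g$, and its mean slack is less than $32g$. In both cases we may halve $g$.
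\end{proof}

The slacks are never written down exactly. The second half of \Cref{lem:invariant} is what allows us to approximate them quickly.

\begin{restatable}[Computing the lengths]{lemma}{Lengths}\label{lem:lengths}
The lengths in step~(\ref{step:lengths}) can be produced in packed form in $O(\lambda^5nD)$ total time over all phases.
\end{restatable}

\begin{proof}[Proof of \Cref{thm:main}]
By \Cref{thm:phase} and \Cref{lem:lengths}, the phases take $O(\lambda^7nD)$ time, which is the claimed bound by~(\ref{eq:params}). At the end $g=4$, so the mean weight of the stored cycle is within $256/M<1/n^2$ of the minimum. Distinct cycle means differ by at least $1/n^2$, so the stored cycle has minimum mean. If its weight is negative, we output it.

Otherwise $\mu\ge-256$, so $\phi$ is valid for the weights $Mw+256$. This remains true when the lowered weights are restored. Since $256n<M$, a shortest path tree for $Mw+256$ is also one for $w$. Dijkstra's algorithm finds it in $O(m+n\log n)$ time.
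\end{proof}

\subsection{A single phase}

The next lemma lists the operations that we need. One should think of $\tau$ as much smaller than $1$.

\begin{restatable}[Graph operations]{lemma}{Ops}\label{lem:ops}
After $O(\tau\,\vol(V))$ preprocessing, the following are available in $G$ and in its reverse. Let $X$ be a fixed vertex set, let $U\subseteq X$ be a set that only grows, and let $p\le\infty$ be fixed. Setting up $X$ and maintaining $U$ take $O(\tau\,\vol(X))$ total time.
\begin{enumerate}
\item The edges of length at most $p$ from a vertex of $X$ into $X\setminus U$ can be listed one at a time, in $O(\lambda^2+\log n)$ time per call and per listed edge. In addition, all calls together spend $O(\tau\,\vol(X))$ time on clean-up.\label{op:list}
\item A single-source Dijkstra search with respect to lengths, on the edges of length at most $p$ in $G[X\setminus U]$, takes $O(\tau\,\vol(S))$ time, where $S$ is the set of vertices settled so far.\label{op:search}
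\item Given a set $Y$, a valid potential on $G[Y]$, and initial labels on $Y$, Dijkstra's algorithm with respect to costs runs on $G[Y]$ in $O(\tau\,\vol(Y))$ time.\label{op:dijkstra}
\item Labels $y$ on $X$ can be maintained so that reading or lowering a label takes $O(\lambda^2+\log n)$ time. Relaxing all edges from $u$ into $X$, that is, setting $y(v)\gets\min\{y(v),y(u)+c(u,v)\}$ for each of them, takes $O(\tau\,\vol(u))$ amortized time.\label{op:labels}
\end{enumerate}
Each label computed by these operations carries a pointer from which the walk that produced it can be traced.
\end{restatable}

A \emph{$p$-cover} of $G[X]$ is a sequence of pairs $(I_1,Y_1),\ldots,(I_k,Y_k)$ such that the sets $I_j$ partition $X$, we have $I_j\subseteq Y_j\subseteq X$, and
\begin{equation}\label{eq:padding}
\text{every walk of length at most $p$ in $G[I_j\cup\cdots\cup I_k]$ that ends in $I_j$ stays inside $Y_j$.}
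\end{equation}
Thus $Y_j\setminus I_j$ is the padding of $I_j$. We require each pair to be of one of two kinds.
\begin{itemize}
\item A \emph{tiny} pair has $|Y_j|^2\le2s|I_j|$. It comes with an explicit list of the edges of length at most $p$ in $G[Y_j]$.
\item An \emph{ordinary} pair has $\vol(Y_j)\le(1+1/\lambda)\vol(I_j)$ and $\vol(Y_j)\le\frac34\vol(X)$.
\end{itemize}
Since lengths are at least $1$, the singletons form a $\frac12$-cover by tiny pairs.

\begin{restatable}[Padded decomposition]{theorem}{Padded}\label{thm:padded}
There is an integer $R=O(\lambda^2)$ with the following property. Given $X$ with $|X|>s$ and given $p\ge1$, a deterministic algorithm outputs one of the following in $O(\tau\,\vol(X))$ time:
\begin{enumerate}
\item a $p$-cover of $G[X]$ or of its reverse, or
\item a \emph{center} $z\in X$ whose in-ball and out-ball of radius $Rp$ in $G[X]$ each have volume more than $\frac34\vol(X)$.
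\end{enumerate}
\end{restatable}

The proof is in \Cref{sec:padded}. We now give the recursive procedure for \Cref{thm:phase}, which is first called with $X=V$. It returns a valid potential on $G[X]$, unless some call finds a cheap cycle, which ends the phase. To apply \Cref{thm:base}, we use the costs as weights and add a source with zero-cost edges to all vertices. Let $p_{\max}=\ell_{\max}/2\ge16n$.

\paragraph{The algorithm on the vertex set $X$:}
\begin{enumerate}
\item (Base case.) If $|X|\le s$, list the edges of $G[X]$ and apply \Cref{thm:base}.
\item Use binary search over $p\in\{\frac12,1,2,4,\ldots,p_{\max}\}$ to find a $p$-cover such that either $p=p_{\max}$, or \Cref{thm:padded} returns a center $z$ for the value $2p$. (Try $p_{\max}$ first. After that, keep one value with a cover and a larger value with a center, and bisect until they are adjacent.) If the cover is for the reverse graph, carry out the remaining steps in the reverse graph and negate the resulting potential.\label{step:search}
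\item If $p=p_{\max}$, let $C=C'=X$. Otherwise, compute $\rho(v)=\max\{d(z,v),d(v,z)\}$, with distances in $G[X]$. Choose $r\in\{(2R+i)p:0\le i<\lambda\}$ such that
\[ C=\{v:\rho(v)\le r\}\quad\text{and}\quad C'=\{v:\rho(v)\le r+p\} \]
satisfy $\vol(C'\setminus C)\le\vol(X)/\lambda$. In both cases let $Z=X\setminus C$.\label{step:core}
\item Recursively compute valid potentials on $Z$, and on $Y_j\cap C'$ for each ordinary pair. For each tiny pair, apply \Cref{thm:base} to the listed edges inside $Y_j\cap C'$.\label{step:recurse}
\item Set $y(v)=0$ for all $v\in X$. A \emph{sweep} goes through the sequence\label{step:sweep}
\[ (Z,Z),\quad(I_1\cap C',\,Y_1\cap C'),\quad\ldots,\quad(I_k\cap C',\,Y_k\cap C'),\quad(Z,Z). \]
For each pair $(I,Y)$, it first runs Dijkstra's algorithm on $G[Y]$ starting from the current labels, using only the listed edges if the pair is tiny. It then relaxes all edges from $I$ into $X$. Perform $T$ sweeps, where $T=1$ if $p=p_{\max}$ and $T=6r/p+4$ otherwise.
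\item Perform one more sweep. If it changes no label, return $y$. Otherwise, output a cheap cycle as in \Cref{lem:cycle}.\label{step:check}
\end{enumerate}

The radius $r$ exists because the $\lambda$ candidate sets $C'\setminus C$ are disjoint. Every vertex of $X$ belongs to some first component $I$ in a sweep. Hence, if the last sweep changes nothing, then $y$ is valid on $G[X]$. In this case there is no negative-cost cycle, and each label is the cost of a walk, so $-15n\le y\le0$.

\begin{lemma}\label{lem:sweep}
Let $P$ be a walk in $G[X]$ from $u$ to $v$. Suppose that $P$ lies inside $Z$ or has length at most $p$, or is such a walk followed by one more edge. If $y(u)\le\xi$ before a sweep, then $y(v)\le\xi+c(P)$ after it.
\end{lemma}
\begin{proof}
Say that a walk from $u$ is \emph{completed} when the sweep relaxes the edges out of its last vertex while that vertex has label at most $\xi$ plus the cost of the walk. It suffices to show that $P$ is completed if it lies inside $Z$ or has length at most $p$. A walk inside $Z$ is completed by the first pair.

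So assume that $\ell(P)\le p$, and let $a$ and $b$ be the first and last vertices of $P$ in $C$. Every vertex between them is within distance $p$ from $a$ and within distance $p$ to $b$, so it lies in $C'$. The part of $P$ before $a$ lies inside $Z$. After the first pair, the label of $a$ is therefore at most $\xi+c(P[u,a])$.

Let $j$ be the least index such that $P[a,b]$ meets $I_j$, and let $a'$ be its last vertex in $I_j$. By~(\ref{eq:padding}), the walk $P[a,a']$ lies in $Y_j\cap C'$, and each of its edges has length at most $p$. Hence the $j$th pair of the cover completes $P[u,a']$, and it relaxes the next edge of $P$. The remainder of $P[a,b]$ meets only sets $I_{j'}$ with $j'>j$. Repeating the argument shows that $P[u,b]$ is completed by a pair of the cover. Whatever follows $b$ lies inside $Z$ and is completed by the final pair.
\end{proof}

The next lemma uses the familiar fact that a long negative path in a set of small diameter closes into a forbidden cycle~\cite{BNW,FHL}. We need it only for the part of the path between its visits to $C$.

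\begin{lemma}\label{lem:cycle}
If the sweep in step~(\ref{step:check}) changes a label, then the algorithm can find a cheap cycle.
\end{lemma}
\begin{proof}
Let $y_T$ be the labels after $T$ sweeps. Tracing a changed label gives a walk $P$ in $G[X]$ that ends at some vertex $v$ and has $c(P)<y_T(v)\le0$.

Suppose first that $p=p_{\max}$. Split $P$ into cycles and a simple path $P'$ that ends at $v$. If none of the cycles had negative cost, then $c(P')\le c(P)<0$, and so $\ell(P')<16n\le p$. \Cref{lem:sweep} would then give $y_T(v)\le c(P')\le c(P)$, a contradiction. So one of the cycles has negative cost.

Now suppose that $p<p_{\max}$. Define the \emph{middle} of a walk to be its part from its first visit to $C$ to its last. We claim that $y_T(v)\le c(P')$ for every walk $P'$ ending at $v$ that avoids $C$ or has a middle of length at most $6r$. To see this, cut the middle greedily into maximal pieces of length at most $p$, each followed by one more edge. Every piece except the last then has length more than $p$, so there are at most $6r/p+1$ pieces. By \Cref{lem:sweep}, each piece needs one sweep, the part before the middle needs one, and the part after it needs two. This proves the claim.

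It follows that $P$ has a middle $Q$, say from $a$ to $b$, with $\ell(Q)>6r$. Through $z$, there are walks of length at most $2r$ in $G[X]$ from $a$ to $b$ and from $b$ to $a$. Substituting the first of these for $Q$ yields a walk to which the claim applies, so this walk costs more than $P$. Therefore $c(Q)<2r$, which means that the number $|Q|$ of edges satisfies $16|Q|>\ell(Q)-2r$. Appending the second walk to $Q$ gives a closed walk with at least $|Q|$ edges and length at most
\[ \ell(Q)+2r<2(\ell(Q)-2r)<32|Q|. \]
One of the cycles into which it splits is cheap.
\end{proof}

\begin{lemma}\label{lem:time}
The procedure takes $O(\lambda^7nD/L)$ time.
\end{lemma}
\begin{proof}
We first bound the time of one call, excluding recursion, by $O(\lambda^2\tau\,\vol(X))$. On a set of $t$ vertices, \Cref{thm:base} takes $O(t^2\lambda\log^3n)$ time. In the base case we have $|X|^2\le s|X|$, and over the tiny pairs we have $\sum_j|Y_j|^2\le2s|X|$. By~(\ref{eq:budget}), the calls to \Cref{thm:base} therefore take $O(\tau\,\vol(X))$ time in total. The same bound covers listing the edges in the base case, and the explicit Dijkstra runs on all tiny pairs in one sweep.

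The sets on which we recurse have total volume at most
\begin{equation}\label{eq:overlap}
\vol(Z)+\vol(C')+\sum_{j\text{ ordinary}}\vol(Y_j\setminus I_j)\le(1+2/\lambda)\vol(X).
\end{equation}
So a sweep takes $O(\tau\,\vol(X))$ time by \Cref{lem:ops}, and there are $O(\lambda^2)$ sweeps. Step~(\ref{step:search}) makes $O(\log\log n)$ calls to \Cref{thm:padded}, and step~(\ref{step:core}) runs two searches. The traced walk in \Cref{lem:cycle} has no more edges than the number of steps spent on the sweeps, and splitting it into cycles takes linear time plus $O(n)$. This happens at most once per phase.

If there is a center, then $C$ contains the intersection of its two balls of radius $2Rp$, so $\vol(Z)<\frac12\vol(X)$. Hence every recursive call has volume at most $\frac34\vol(X)$. A set of volume at most $sD$ is a base case, so the recursion depth is $O(\lambda)$ by~(\ref{eq:params}). By~(\ref{eq:overlap}), the total volume at each depth is $O(\vol(V))$. The running time is thus $O(\lambda^3\tau\,\vol(V))=O(\lambda^7nD/L)$.
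\end{proof}

This completes the proof of \Cref{thm:phase}.

\section{Padded Decomposition}\label{sec:padded}

We now prove the decomposition theorem, which we recall for convenience.

\Padded*

\subsection{Growing one ball}

We describe the search for an in-ball around a vertex $z\in X\setminus U$, where $U$ holds the vertices removed so far. Out-balls are symmetric. Let $H$ consist of the edges of length at most $p$ in $G[X\setminus U]$, and let $B_i=\{v:d_H(v,z)\le ip\}$. Let $N_i$ consist of $B_i$ and the tails of all edges of $H$ that enter $B_i$. Note that $N_i\subseteq B_{i+1}$.
\begin{enumerate}
\item (Explicit stage.) Run the usual Dijkstra algorithm backward from $z$, listing edges one at a time. For $i=0,1,2,\ldots$, once $B_{i+1}$ has been scanned, test whether
\[ |N_{i+1}|^2\le2s|B_i|. \]
If so, \emph{succeed} with the tiny pair $(B_i,B_{i+1})$. Abandon this stage as soon as more than $s$ vertices have been discovered.
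\item (Packed stage.) Start again from $z$, using operation~(\ref{op:search}) of \Cref{lem:ops}. \emph{Succeed} with the ordinary pair $(B_i,B_{i+1})$ at the first $i$ for which
\[ |B_i|>s\qquad\text{and}\qquad\vol(B_{i+1})\le(1+1/\lambda)\vol(B_i). \]
If the settled vertices exceed volume $\frac34\vol(X)$ before this happens, stop and \emph{overflow}.
\end{enumerate}

\begin{lemma}\label{lem:ball}
The search only settles vertices within distance $Rp$ of $z$, for some $R=O(\lambda^2)$. Apart from clean-up, it takes $O(\tau\,\vol(I))$ time if it succeeds with $(I,Y)$, and $O(\tau\,\vol(X))$ time if it overflows.
\end{lemma}
\begin{proof}
A failed test at index $i$ of the explicit stage gives $|B_{i+2}|^2>2s|B_i|$, or equivalently
\[ \log\frac{2s}{|B_{i+2}|}<\frac12\log\frac{2s}{|B_i|}. \]
After $O(\log\log(4s))=O(\lambda)$ failures, this quantity is less than $1$ and the ball has more than $s$ vertices. So the explicit stage ends at an index $O(\lambda)$. If it is abandoned, then $|B_{i_0}|>s$ for some $i_0=O(\lambda)$. From index $i_0$ onward, the volume of the ball exceeds $sD$, and each failed test of the packed stage multiplies it by more than $1+1/\lambda$. Since $\vol(X)\le3nD$, there are $O(\lambda\log(3n/s))=O(\lambda^2)$ such failures.

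The explicit stage lists each edge at most once, and only edges between discovered vertices. If it succeeds, it has listed at most $|N_{i+1}|^2\le2s|I|$ edges, including all edges of $H[Y]$. If it is abandoned, it has listed $O(s^2)$ edges, and in that case $|I|>s$ upon success and $|X|>s$ upon overflow. Each listed edge costs $O(\lambda^2+\log n)$ time, so~(\ref{eq:budget}) pays for this stage. The packed stage settles vertices of volume at most $2\vol(I)$ if it succeeds, and at most $\vol(X)$ if it overflows.
\end{proof}

\subsection{Collecting the balls}

The outer loop is that of Li~\cite{Li}, who keeps a separate union of balls for each direction.
\begin{enumerate}
\item Start with $U^-=U^+=\emptyset$.
\item While both sets have volume less than $\frac12\vol(X)$:
 \begin{enumerate}
 \item Pick $z\in X\setminus(U^-\cup U^+)$. Run the in-ball search with $U=U^-$ and the out-ball search with $U=U^+$, alternating their elementary steps. If one overflows, the other continues alone.
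 \item When one search succeeds with $(I,Y)$, drop the other. Record the pair for this direction, and add $I$ to the corresponding set $U^\pm$.
 \item If both searches overflow, return the center $z$.
 \end{enumerate}
\item Let $U^\pm$ be the set that reached half of the volume. Return the pairs of this direction in the order they were recorded, followed by the ordinary pair $(X\setminus U^\pm,X\setminus U^\pm)$.
\end{enumerate}

\begin{proof}[Proof of \Cref{thm:padded}]
If both searches overflow, then by \Cref{lem:ball} both balls of radius $Rp$ around $z$ have volume more than $\frac34\vol(X)$ in subgraphs of $G[X]$, and hence in $G[X]$.

Otherwise, suppose that we return the in-balls; out-balls give a cover of the reverse graph in the same way. When $(I_j,Y_j)=(B_i,B_{i+1})$ was recorded, the set $X\setminus U^-$ was equal to $I_j\cup\cdots\cup I_k$. A walk of length at most $p$ inside this set uses only edges of $H$. If it ends in $B_i$, then all of its vertices lie in $B_{i+1}$. This is~(\ref{eq:padding}). The size conditions on the pairs follow from the stopping rules.

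A dropped search takes at most one more step than the successful one. The sets $I$ of each direction are disjoint, so all successful iterations take $O(\tau\,\vol(X))$ time by \Cref{lem:ball}, including clean-up. A double overflow happens at most once and takes the same time.
\end{proof}

\section{Packed Data Structures}\label{sec:packed}

It remains to prove \Cref{lem:lengths,lem:ops}. Let $B$ be the smallest power of two that is at least $n/s$, so that $\log B=O(\lambda)$. Divide the vertices into at most $s$ \emph{groups} of at most $B$ consecutive vertices. A \emph{tile} is the set of edges from one group to another, possibly the same one. Within its tile, an edge is described by an $O(\lambda)$-bit record containing the positions of its endpoints in their groups and the logarithm of its length. The \emph{packed form} stores the records of each tile consecutively, so that many of them share a word.

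We rely on standard word-parallel techniques~\cite{AH,Batcher}, which we summarize as follows. A floating-point number has a sign, a mantissa, and an exponent of $O(\log L)$ bits.

\begin{lemma}[Packed lists]\label{lem:lists}
A list of $N\le2^{O(\lambda)}$ records of $J$ bits each, where $J=O(L)$ is a power of two, occupies $O(1+NJ/L)$ words. Each of the following takes $O(\lambda^2)$ time per word:
\begin{enumerate}
\item moving, comparing, or adding fields in all records at once, including floating-point addition, or changing $J$ by a factor of two;
\item sorting by given fields;
\item deleting all flagged records, or all but the first record with each key;
\item \emph{joining} with a table that has distinct keys, which copies into each record the table entry with the same key, if there is one. Here the words of the table are counted as well.
\end{enumerate}
\end{lemma}
\begin{proof}
With a guard bit per field, the additions, comparisons, and conditional copies for all records of a word take $O(1)$ word operations. The masks are precomputed. Aligning or normalizing a mantissa takes $O(\log L)$ conditional shifts by powers of two, and so does changing the record width. Batcher's bitonic sorting network has $O(\log^2N)$ stages. Each stage compares records whose indices differ in one fixed bit, so it takes $O(1)$ time per word. To delete records, sort by the flag and truncate. Duplicates are flagged by comparing the sorted list with a copy shifted by one record. To join, sort both lists together with table entries first among equal keys, and spread the entries by shifts of $1,2,4,\ldots$ records.
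\end{proof}

Accessing a single record takes $O(1)$ time, so binary search in a sorted list takes $O(\lambda)$ time. Temporary dictionaries indexed by vertices, groups, or tiles are balanced search trees. They are created in $O(1)$ time and accessed in $O(\log n)$ time.

\subsection{Graph operations}

\Ops*

\begin{proof}
We describe one direction. In preprocessing, we sort each tile by (tail, length, head), and we sort a second copy by head. A \emph{segment} consists of the edges of a tile with the same tail and the same length. We cut each segment into consecutive \emph{bundles} of $O(1)$ words. A vertex $u$ has $O(s\log n)$ segments and $O(s\log n+\lambda\deg(u)/L)$ bundles, which we locate by binary search. By~(\ref{eq:budget}), we can afford $O(\lambda^3\log n)$ time per segment and $O(\lambda^3)$ time per bundle within a budget of $O(\tau\,\vol(u))$.

\emph{Vertex sets.} To represent a set $S$, we store for each tile its edges with head in $S$. They are kept in several \emph{runs}, each sorted by (tail, length, head). To insert $v$, we take the edges entering $v$ from each of the at most $s$ relevant tiles and make them a new run of that tile. We may attach an $O(\lambda)$-bit tag for $v$ to these records. Runs are merged as in a binary counter: two runs that stand for equally many insertions are replaced by their sorted union. A tile receives at most $B$ insertions, so it has $O(\lambda)$ runs, and each record takes part in $O(\lambda)$ merges. The amortized time for inserting $v$ is
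\[ O\big(\lambda\cdot\lambda^2\cdot\lambda\deg(v)/L+s(\lambda^2+\log n)\big)=O(\tau\,\vol(v)). \]
A bundle is an interval of the sorted tile, so its edges are consecutive in each run. After looking up the tile once for the whole segment, we find them by binary search in all runs in $O(\lambda^2)$ time. They occupy $O(1)$ words. We can therefore \emph{filter} a bundle in $O(\lambda^2)$ time, keeping either its edges with head in $S$, together with their tags, or its other edges. We represent $X$ and $U$ in this way.

\emph{Operation~(\ref{op:list}).} Give each vertex of $X$ a linked list of its segments of length at most $p$, and give each segment a linked list of its bundles. To list edges, filter the bundles in turn by $X$ and by $U$, and output the surviving edges. A bundle without survivors can never have any again, so we unlink it, and we also unlink empty segments. This is the clean-up, and it happens once per bundle and segment. Every other bundle that we visit yields an edge.

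\emph{Operation~(\ref{op:labels}).} Each vertex has an explicit label, and each group has fewer than $B$ pending \emph{offers}. An offer consists of a value and a set of heads in the group. The true label of $v$ is the minimum of its explicit label and the values of the offers containing $v$. To relax the edges out of $u$, we filter each segment of $u$ by $X$ and turn it into an offer of value $y(u)+c$, where $c$ is the common cost of its edges.

The pending offers of a group are numbered and arranged in a binary counter. A run stands for $2^j$ consecutive offers. For each head occurring in them, it holds one $O(\lambda)$-bit record naming the best offer, and it is sorted by head. To merge two runs, we sort the values of their offers by comparisons and join the resulting ranks to the records. We then sort by (head, rank) and keep the first record for each head. Once $B$ offers are pending, they form a single run with at most $B$ records. We then transfer these records to the explicit labels one at a time, and discard the offers.

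Each offer and each record takes part in $O(\lambda)$ merges. The amortized time is thus $O(\lambda(\lambda^2+\log n))$ per segment plus $O(\lambda^4/L)$ per edge, for a total of $O(\tau\,\vol(u))$. Reading a label takes one binary search in each of $O(\lambda)$ runs. Lowering a label changes only the explicit label.

\emph{Operations~(\ref{op:search}) and~(\ref{op:dijkstra}).} For operation~(\ref{op:dijkstra}), let $\psi$ be the given potential. We build the set $Y$, tagging each vertex with its rank within its group in order of decreasing $\psi$. Dijkstra's algorithm repeatedly settles the unsettled vertex $v$ that minimizes $y(v)-\psi(v)$. We maintain the set of settled vertices. When $u$ is settled, we insert it into this set and create offers from its segments, filtered so that only unsettled heads in $Y$ remain.

Offers are merged as above, except that each run is finally sorted by (offer, tag). The records of one offer then appear in order of increasing key, where the key of a record with head $v$ is the value of the offer minus $\psi(v)$. A binary heap holds the keys of the explicit labels and the key of the first unconsumed record of every pending offer. We pop the minimum and, if it is a record, consume it. We settle its vertex unless that vertex is already settled. Merges use only unconsumed records and rebuild the heap entries of their offers, at a further $O(\lambda+\log n)$ time per offer. Transfers to explicit labels skip settled heads.

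A record is consumed only when its head is settled, so the heap always yields the correct next vertex. When $v$ is settled, it has at most one record in each of $O(\lambda)$ runs, and it appears in no later offer. Hence $v$ is popped $O(\lambda)$ times. Each settled vertex $u$ therefore accounts for $O(\tau\,\vol(u))$ time.

Operation~(\ref{op:search}) is the same with lengths in place of costs and with $\psi=0$. It needs no tags, skips the segments of length more than $p$, and filters by the existing sets $X$ and $U$. It thus has no setup cost.

Finally, each offer stores its edge length and a pointer to the label from which it was created. Whenever a label is obtained from an offer, we create a permanent node holding the vertex, this length, and this pointer. Following the pointers traces the walk.
\end{proof}

\subsection{Maintaining the slacks}

\Lengths*

\begin{proof}
Let $x_t$, $\phi_t$, and $\mu_t$ be the values at the start of phase $t$, where $0\le t<2^k$ and $2^k=O(L)$. Define $\delta_j=16^{-2^j}$, so that $\delta_{j+1}=\delta_j^2$. For each $j\in\{0,\ldots,k\}$, \emph{level} $j$ stores floating-point approximations of all slacks with relative error at most $\delta_j$, as they were at the most recent phase divisible by $2^j$. It also stores $\phi$ and $\mu$ from that phase. Its records have $O(2^j+\lambda)$ bits and are packed by tile. Level $k$ is computed once from the input, in $O(m\log L+n)$ time. In each phase, we update the levels that are due, from the largest $j$ downward.

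Suppose that level $j<k$ is due in phase $t$. Level $j+1$ describes a phase $t'$ with $0\le t-t'\le2^j$. For every edge $(u,v)$,
\[ x_t(u,v)=x_{t'}(u,v)+\big(\alpha(u)-\beta(v)\big),\qquad\text{where }\beta=\phi_t-\phi_{t'}\text{ and }\alpha=\beta-(\mu_t-\mu_{t'}). \]

We first approximate $\alpha(u)-\beta(v)$ with relative error $\delta_j^2$ for all edges of a tile. Sort the at most $2B$ exact numbers $\alpha(u)$ and $\beta(v)$ of the tile, breaking ties arbitrarily, and number them from $0$. For a bit position $h$, the \emph{$h$-pivot} of a number is the number whose rank agrees with its rank above bit $h$, has a one in bit $h$, and has zeros below. For each number and each $h$ for which the pivot exists, we compute the difference to the pivot exactly and round it to $O(2^j)$ mantissa bits. We join the ranks to the edges, and then for each $h$ we join these rounded differences.

If $h$ is the highest bit in which the ranks of $\alpha(u)$ and $\beta(v)$ differ, then the two numbers have the same $h$-pivot $\pi$, and it lies between them. So $\alpha(u)-\beta(v)=(\alpha(u)-\pi)+(\pi-\beta(v))$ is a sum without cancellation. One floating-point addition gives it to the required accuracy.

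We add this approximation to that of $x_{t'}$, and round the sum with relative error at most $\delta_j/2$. By \Cref{lem:invariant}, we have $0<x_{t'}\le2^{2^j}x_t$, and hence also $|x_t-x_{t'}|\le2^{2^j}x_t$. The error before rounding is therefore at most
\[ 2\cdot2^{2^j}\delta_j^2\,x_t=2\cdot8^{-2^j}\delta_j\,x_t\le\delta_jx_t/4. \]
After rounding, the relative error is at most $\delta_j$, as required.

Level $0$ provides $\tilde x$ within a factor $1\pm\frac1{16}$ of the current slack $x$. Let $\ell_0$ be the smallest power of two that is at least $\frac32\tilde x/g$. Then $x/g\le\ell_0\le4x/g$, and $\ell_0\ge1$ because $x\ge g$. We obtain $\ell=\min\{\ell_0,\ell_{\max}\}$ for all edges by packed operations.

For the running time, the edge lists and tables in one update of level $j$ occupy $O(ns+m(2^j+\lambda)/L)$ words, since there are at most $s^2$ tiles and $B<2n/s$. We apply $O(\lambda)$ operations of \Cref{lem:lists} to them, and building the tables takes $O(ns\lambda^2)$ time. Level $j$ is updated $O(L/2^j)$ times, for a total of $O(\lambda^3(nsL+\lambda m))=O(\lambda^4nD)$ time. There are $k+1=O(\lambda)$ levels.
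\end{proof}

\end{document}
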